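\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\title{Pluricanonical embeddings away from rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\up}[1]{\lceil{#1}\rceil}
\newcommand{\down}[1]{\lfloor{#1}\rfloor}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Nklt}{Nklt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{Prbm}{\bf Problem}
\numberwithin{equation}{section}

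\begin{document}
\begin{abstract}
Let $V$ be a complex nonsingular projective 3-fold of general type. We
prove that, for all $m\geq 77$, the system $|mK_V|$ has no base points
and separates points and tangent vectors outside the union of the
rational curves of $V$. This can fail for $m=52$. We also prove the
same statement in every dimension, with a constant depending only on
the dimension. A main step is the inequality $K_X^2\cdot S>1/496$ for
every non-uniruled surface $S$ in a minimal 3-fold $X$ of general type.
\end{abstract}
\maketitle
\tableofcontents

{\bf Notations}
\begin{tabbing}
\= aaaaaaaaaaaaaaaaaa\= \kill
\> $Y$ \> a nonsingular projective variety of general type\\
\> $V$ \> such a variety of dimension 3\\
\> $X$, $H$ \> a minimal (or canonical) model, and $H=K_X$\\
\> $\varphi_m$ \> the rational map given by $|mK|$\\
\> $U(Y)$, $U(X)$ \> the set of smooth points lying on no rational curve\\
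\> $W^\nu$ \> the normalization of $W$\\
\> $t^+$ \> $\max\{t,0\}$\\
\> $\Phi(a,v)$ \> $a/2+\sqrt{a^2/4+v^2}$, the positive root of $q^2=aq+v^2$
\end{tabbing}

\section{\bf Introduction}

Let $Y$ be a nonsingular projective variety of general type, of
dimension $n$. We say that $|mK_Y|$ {\it embeds} a subset $U\subset Y$
if it has no base point in $U$, the differential of $\varphi_m$ is
injective at each point of $U$, and $\varphi_m$ is injective on $U$.

For $n=2$ and $m\geq 5$, Bombieri's theorem \cite{Bom} gives more than
the birationality of $\varphi_m$. It also locates the points where
$\varphi_m$ is not an embedding: they all lie on rational curves. In
higher dimensions, Hacon and McKernan \cite{HM}, Takayama \cite{Ta06}
and Tsuji \cite{Ts} proved that $\varphi_m$ is birational once $m$
exceeds a constant depending only on $n$. One would like to have the
other half of Bombieri's theorem as well.

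\begin{Prbm}
Is there a constant $N(n)$ such that $|mK_Y|$ embeds $U(Y)$ for all
$m\geq N(n)$ and all $Y$ of dimension $n$? How large is $N(3)$?
\end{Prbm}

For 3-folds, J.~A.~Chen and M.~Chen \cite{CC} proved that $\varphi_m$
is birational for $m\geq 77$. The bound was lowered to 73, 61 and 57 in
\cite{CC2}, \cite{CC3} and \cite{Ch}, and Zhang \cite{Zh} obtained
generic finiteness for $m\geq 38$. Bie, Du and Yu \cite{BDY} recently
proved the optimal volume bound $\Vol(V)\geq 1/420$. These results on
$\varphi_m$ concern general points, and do not say which points are
general enough. On the other hand, Takayama \cite{Ta08} showed that the
augmented base locus of $K_Y$ is uniruled. Thus some $|mK_Y|$ embeds
$U(Y)$, but $m$ depends on $Y$. Theorems of Fujita type
\cite{AS,Ko97} bound $m$ in terms of the canonical index, which is
unbounded. We know of no earlier bound independent of $Y$ for $n\geq 3$.

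We answer Problem 1 for 3-folds, in the same range of $m$ as in
\cite{CC}.

\begin{thm}[=Theorem \ref{main}]\label{A}
Let $V$ be a nonsingular projective 3-fold of general type. Then
$|mK_V|$ embeds $U(V)$ for all $m\geq 77$.
\end{thm}

In particular, for $m\geq 77$, every fixed divisor of $|mK_V|$ is
uniruled, and $\varphi_m$ is birational on every non-uniruled surface
in $V$. The constant cannot be lowered very much.

\begin{thm}[=Example \ref{K3}]\label{B}
There is a nonsingular projective 3-fold $V$ of general type such that
$|52K_V|$ does not embed $U(V)$.
\end{thm}

The first question of Problem 1 has a positive answer in all
dimensions.

\begin{thm}[=Theorem \ref{higher}]\label{C}
For each $n$ there is an integer $N(n)$ such that $|mK_Y|$ embeds
$U(Y)$ for all $m\geq N(n)$ and all nonsingular projective $n$-folds
$Y$ of general type.
\end{thm}

Rational curves have to be removed here, even on the smooth locus of a
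canonical 3-fold (Example \ref{flip}). By Theorems \ref{A} and \ref{B},
the optimal $N(3)$ lies between 53 and 77. We have not been able to
determine it. Nor do we lower the known bound for birationality alone:
what is new is the conclusion.

We now describe the method. A subvariety through a point of $U(X)$ is
not uniruled, but it may be an elliptic curve or a K3 surface. So the
usual lower bound for its canonical degree, which comes from its being
of general type, is not available. Instead we use that $K_X$ is an {\it
integral} Weil divisor. The denominators of its restriction to a log
canonical center force a boundary in the adjunction formula (Lemma
\ref{frac}). This bounds the degree of curves and, together with a
theorem of Birkar \cite{Bir}, of centers of any dimension. For surfaces
in 3-folds, a lattice argument gives an explicit bound.

\begin{thm}[see Theorem \ref{surf}]\label{D}
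Every non-uniruled surface $S$ in a minimal 3-fold $X$ of general type
satisfies $K_X^2\cdot S>1/496$.
\end{thm}

The centers are then cut down by the method of Ein--Lazarsfeld
\cite{EL}, Kawamata \cite{Ka97} and Helmke \cite{He}. The idea of
keeping track of the multiplicity still missing at a point, called the
defect below, is theirs. We arrange the method so that it also treats
tangent vectors. Theorems \ref{A} and \ref{D} use the volume bound of
the preprint \cite{BDY}. Theorems \ref{B} and \ref{C} do not.

Section 2 contains the reduction to minimal models and the lemma on
adjunction. In Section 3 we bound the degrees of surfaces and curves.
Section 4 sets up the cutting procedure, and Section 5 proves Theorem
\ref{A}. Section 6 treats higher dimensions, and Section 7 gives the
examples.

We work over $\bC$. Numerical equivalence is written $\equiv$. Curves
and surfaces are irreducible.

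\section{\bf Technical preparations}

\begin{setup}\label{red}{\bf Reduction step.}
Run a minimal model program from $Y$ to a minimal model, with
$\bQ$-factorial terminal singularities, and then pass to the canonical
model \cite{BCHM}. The exceptional locus of each contraction is covered
by rational curves \cite{Ka91}. By induction, all these maps are
isomorphisms near each point of $U(Y)$. So it suffices to show that
$|mH|$ embeds $U:=U(X)$, where $X$ is the minimal or the canonical
model.

The union of the rational curves of $X$ is a countable union of closed
uniruled subvarieties, and every point of a uniruled subvariety lies on
a rational curve. Let $W$ be a subvariety of dimension $d>0$ which
meets $U$. Then $W$ is not uniruled, its very general point lies in
$U$, and $H^d\cdot W>0$. Given finitely many points of $U$, we can
write $H$, up to $\bQ$-linear equivalence, as an ample divisor plus an
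effective one missing these points. Thus the usual tie breaking is
available near them.
\end{setup}

We quote two results.

\begin{thm}[{\cite[Theorem 1.1]{BDY}}]\label{420}
A minimal 3-fold $X$ of general type has $K_X^3\geq 1/420$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.3]{Bir}}]\label{birkar}
Given $d$ and $\epsilon>0$, there is an integer $l>0$ with the
following property. Let $Z$ be a projective $\epsilon$-lc variety of
dimension $d$ with $K_Z$ pseudo-effective. Let $N$ be a big integral
divisor with $N-K_Z$ pseudo-effective. Then $|lN|$ gives a birational
map.
\end{thm}

\begin{setup}\label{adj}{\bf Adjunction.}
Let $(Z,\Delta)$ be a normal projective pair with $\Delta\geq 0$, and
let $H$ be a $\bQ$-Cartier integral Weil divisor on $Z$. Let $W$ be a
subvariety contained neither in the singular locus of $Z$ nor in the
support of $H$. We define a $\bQ$-divisor $B$ on $W^\nu$ in two
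situations.

\smallskip
(A) At the generic point of $W$ the pair is lc, with exactly one lc
place $F$, whose center is $W$. On a log resolution $\pi:Z'\to Z$ write
$K_{Z'}+F+\Delta'=\pi^*(K_Z+\Delta)$, and let $f:F\to W^\nu$ be the
induced map. The coefficient of a prime divisor $Q$ in $B$ is $1-t$,
where $t$ is the lc threshold of $f^*Q$ with respect to
$(F,\Delta'|_F)$ over the generic point of $Q$. In the same way $B$ is
defined on every higher model of $W^\nu$. By subadjunction
(\cite{Ka98}, \cite{Am}, \cite[\S 8.6]{Ko07}), on each model
$$(K_Z+\Delta)|_W\sim_\bQ K+B+J,$$
where $J$ is the push-forward of a nef divisor on a fixed high model.

\smallskip
(B) $\dim Z=3$, $W=C$ is a curve on a component $S$ of $\down{\Delta}$,
and the pair is plt at the generic point of $C$. Use the notation of
(A), with $F$ the strict transform of $S$. The strict transform $C^\nu$
of $C$ has a coefficient $1-\kappa$ in $\Delta'|_F$, with
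$0<\kappa\leq 1$. Let $C^*$ be the numerical pull-back of $C$ from
$S^\nu$ to $F$, and put $C^2:=(C^*)^2$. We may assume that
$\Delta'|_F+C^*$ has simple normal crossing support. Define $B$ by
$(K_F+\Delta'|_F+\kappa C^*)|_{C^\nu}=K_{C^\nu}+B$. Then
$$\deg(K_{C^\nu}+B)=(K_Z+\Delta)\cdot C+\kappa C^2.$$
\end{setup}

For a point $x$ of a curve $C$, let $\gamma_x$ be the degree over $x$
of the conductor divisor on $C^\nu$. Suppose $r=\mult_xC\geq 2$. Then
$\gamma_x\geq r$, since the conductor lies in $\fm_x$. If the
singularity is planar, then $\gamma_x\geq r(r-1)$.

\begin{lem}\label{frac}
In both situations, $B\geq\up{H|_{W^\nu}}-H|_{W^\nu}$. If $W$ is a
curve with $H\cdot W>0$ and $x\in W$ is a smooth point of $Z$, then
$\deg B\geq 1+\gamma_x-H\cdot W$.
\end{lem}

\begin{proof}
We may assume that $\pi$ resolves $H$ too. Let $j$ be an integer. By
the Kawamata--Viehweg vanishing theorem,
$R^1\pi_*\OO(\up{j\pi^*H-\Delta'}-F)=0$. So, locally over $Z$, sections
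of $\up{j\pi^*H-\Delta'}|_F$ lift to sections of
$\up{j\pi^*H-\Delta'}$. These are sections of $\OO_Z(jH)$, because $H$
is integral and $\Delta\geq 0$. In situation (B), the same vanishing on
$F$ first lifts local sections of $\up{jH|_{C^\nu}-B}$ to sections of
$$\up{(j\pi^*H-\Delta')|_F-\kappa C^*}+C^\nu\leq
\up{(j\pi^*H-\Delta')|_F}.$$

Write $H|_{W^\nu}=\sum h_QQ$ and $B=\sum b_QQ$, and localize $Z$ at a
codimension one point of $W$. We have shown the following. If a
rational function $\phi$ on $W$ satisfies
${\rm ord}_Q\phi+jh_Q>b_Q-1$ at all $Q$ over this point, then $\phi$ is
the restriction of a local section of $\OO_Z(jH)$. In particular
${\rm ord}_Q\phi+jh_Q\geq 0$.

Take $j=-1$, and take $\phi$ of order $\up{h_Q}-1$ at one $Q$ and of
large order at the others. The conclusion fails for $\phi$, so
$b_Q\geq\up{h_Q}-h_Q$.

Now let $W$ be a curve and take $j=0$. Over $x$, the ideal
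$\OO_{W^\nu}(-\down{B})$ lies in $\OO_W$, hence in the conductor. So
$B$ has degree at least $\gamma_x$ over $x$. The $h_Q$ over $x$ are
integers. Hence the rest of $B$ has degree at least
$\deg\up{H|_{W^\nu}}-H\cdot W\geq 1-H\cdot W$.
\end{proof}

\section{\bf Lower bound of the degree of surfaces and curves}

In Sections 3, 4 and 5, $X$ is a minimal 3-fold of general type. A
non-uniruled surface $S\subset X$ meets $U$, so $H^2\cdot S>0$. Set
$$u(S):=(H^2\cdot S)^{-1/2},\qquad
c(S):=\inf\{\sigma\mid \sigma H-S\text{ is big}\}.$$
Let $\tilde S$ be the minimal resolution of $S^\nu$ and put
$P=H|_{\tilde S}$. Then $K_{\tilde S}$ is pseudo-effective, and
adjunction gives
\begin{equation}\label{normal}
P+S|_{\tilde S}\equiv K_{\tilde S}+\Theta,\qquad \Theta\geq 0.
\end{equation}

\begin{thm}\label{surf}
Every non-uniruled surface $S\subset X$ has $u(S)<22.25$.
\end{thm}

\begin{proof}
Put $p=1/u(S)$ and $k=P\cdot K_{\tilde S}$. Suppose $p\leq 1/22.25$.
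The Hodge index theorem gives $H\cdot S^2\leq p^4/H^3$. By
\eqref{normal} and Theorem \ref{420},
\begin{equation}\label{k}
k\leq p^2+420p^4<p/12.
\end{equation}

Let $\tau:\tilde S\to T$ be the map to the minimal model and put
$P_T=\tau_*P$. Write $P=\tau^*P_T-\sum m_iE_i$, where the $E_i$ are the
total transforms of the exceptional curves and $m_i=P\cdot E_i\geq 0$.
Then
$$k=P_T\cdot K_T+\sum m_i,\qquad p^2\leq P_T^2\leq p^2+k^2.$$
Let $\RR$ be the finite set of curves on $T$ whose strict transforms
are contracted to points of $X$. Since $H$ is Cartier outside finitely
many points, $P_T$ is the sum of an integral divisor $\Lambda$ and a
$\bQ$-divisor supported on $\RR$.

For $G\geq 0$ supported on $\RR$, let $\mu(G)$ be the largest
multiplicity of $G$ at a point. The strict transform of $G$ is
orthogonal to $P$, so
\begin{equation}\label{PG}
P_T\cdot G\leq\mu(G)\sum m_i\leq \mu(G)k.
\end{equation}
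If $G^2>0$, the Hodge index theorem gives $P_T\cdot G\geq p\sqrt{G^2}$.
So, by \eqref{k}, every nonzero such $G$ satisfies
\begin{equation}\label{144}
\mu(G)^2>144\,G^2.
\end{equation}

{\bf Case 1.} $K_T\not\equiv 0$.

Then $0<P_T\cdot K_T<1$, so $K_T\cdot R\geq 1$ for some $R\in\RR$. Put
$\mu=\mu(R)$, $l=\max\{\mu,3\}$ and $G=lK_T+R$. By adjunction,
$R^2\geq\mu(\mu-1)-2-K_T\cdot R$. Thus
$G^2\geq 2l-3+\mu(\mu-1)\geq l^2/3$. On the other hand
$P_T\cdot G\leq lk$ by \eqref{PG}. Hence $k\geq p/\sqrt3$, which
contradicts \eqref{k}.

\smallskip
From now on $K_T\equiv 0$. For $R\in\RR$, the number $R^2$ is even and
at least $\mu(R)(\mu(R)-1)-2$. So \eqref{144} gives
$R^2\in\{0,-2\}$ and $\mu(R)\leq 2$. It also shows that two
$(-2)$-curves of $\RR$ have intersection number at most 2.

\smallskip
{\bf Case 2.} The intersection matrix of $\RR$ is not negative
definite.

Then $\RR$ contains a curve of square zero, or an extended Dynkin
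diagram of $(-2)$-curves. So it supports a nef cycle $F$ of one of
Kodaira's types, with $F^2=0$. We have $\mu(F)\leq 7$, except that
$\mu(F)=11$ for type II$^*$. By \eqref{PG}, $0<P_T\cdot F<1$. Hence
$d:=F\cdot R\geq 1$ for some $R\in\RR$.

The divisor $G=2F+R$ has $G^2\geq 4d-2$ and $\mu(G)\leq 2\mu(F)+2$.
This contradicts \eqref{144}, unless $F$ is of type II$^*$ and $d=1$.
In that case $R$ meets $F$ only in the component of multiplicity one.
Give $R$ the coefficient 11, and give the components of multiplicities
$1,2,3,4,5,6,4,2,3$ the coefficients
$$22,\ 33,\ 44,\ 55,\ 66,\ 78,\ 52,\ 26,\ 39.$$
The resulting $G$ has $G^2\geq 144$ and $\mu(G)=144$, again against
\eqref{144}.

\smallskip
{\bf Case 3.} The intersection matrix of $\RR$ is negative definite.

Then $\RR$ is a union of $ADE$ configurations, of total rank at most
19. Let $P_0$ be the projection of $P_T$, equivalently of $\Lambda$, to
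$\RR^\perp$. Let $w$ be the largest diagonal entry of the inverse
Cartan matrix, with $w=0$ if $\RR$ is empty. By \eqref{PG},
$\sum_{R\in\RR}P_T\cdot R\leq 2k$. The triangle inequality in the root
lattice now gives
\begin{equation}\label{P0}
P_0^2\leq P_T^2+4wk^2<\frac1{495}\Big(1+\frac{1+4w}{144}\Big).
\end{equation}
Let $I$ be the exponent of the discriminant group of $\RR$. Then $IP_0$
is integral, so $P_0^2=P_0\cdot\Lambda\geq 1/I$. If $I=\prod q_i$ with
$q_i$ powers of distinct primes, the rank of $\RR$ is at least
$\sum(q_i-1)$.

Suppose $w>6$. Then $\RR$ has a component $E_7$, $E_8$ or $D_n$ with
$n\geq 9$. A configuration of rank at most 12 has exponent at most 105,
and one of rank at most 10 has exponent at most 60. So
$I\leq\max\{2\cdot 105,4\cdot 60\}=240$. But $w\leq 30$, and
\eqref{P0} gives $P_0^2<1/268$. This is a contradiction.

Suppose $w\leq 6$. Then \eqref{P0} gives $P_0^2<1/420$, so $I>420$. The
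possibilities with $\sum(q_i-1)\leq 19$ are
$$I=2\cdot3\cdot7\cdot11,\quad 2\cdot9\cdot5\cdot7,\quad
4\cdot3\cdot5\cdot11,\quad 8\cdot3\cdot5\cdot7.$$
In each case $\sum(q_i-1)=19$. So $\RR=\bigoplus A_{q_i-1}$, which has
discriminant $I$. Then $\Lambda$ and $\RR$ span an even lattice of
signature $(1,19)$, whose discriminant has absolute value $IP_0^2<2$.
It is therefore unimodular. This is impossible, since $8\nmid 18$.
\end{proof}

A surface of small degree is contained in a small multiple of $H$.

\begin{lem}\label{cheap}
Every non-uniruled surface $S\subset X$ satisfies
$$u(S)^2\leq 420\big((1+1/c(S))^3-1\big).$$
\end{lem}

\begin{proof}
By \eqref{normal},
$(H-sS)|_{\tilde S}\equiv(1+s)P-s(K_{\tilde S}+\Theta)$. So the
restricted volume of $H-sS$ on $S$ is at most $(1+s)^2P^2$. The
derivative of $\Vol(H-sS)$ is $-3$ times this restricted volume
\cite[\S 4]{LM}. Integrating over $0\leq s\leq 1/c(S)$ gives
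$H^3\leq((1+1/c(S))^3-1)P^2$. Now apply Theorem \ref{420}.
\end{proof}

\begin{prop}\label{curve}
Let $\Delta\equiv cH$ be an effective $\bQ$-divisor, and let
$C\subset\Nklt(X,\Delta)$ be a curve through $x\in U$. Put $a=2+c$ and
$q=\mult_xC/(H\cdot C)$. Then either $q\leq a$, or $C$ lies on a
component $S$ of $\down{\Delta}$ with $C^2\geq 0$ on $S^\nu$. In the
second case, with $u=u(S)$ and $e=\mult_xS$:
\begin{itemize}
\item[(i)] $q\leq\Phi(a,u)$ if $C$ is smooth at $x$;
\item[(ii)] $q\leq\Phi(2a/3,2u/\sqrt3)$ if $C$ is singular at $x$ and
$e=1$;
\item[(iii)] $q\leq\Phi(a,\sqrt e\,u)$ if $e\geq 2$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\xi=H\cdot C$ and $r=\mult_xC$. Note that $C^\nu$ has positive
genus and that $1+\gamma_x\geq r$. After scaling $\Delta$ down, we may
assume that the pair is lc, but not klt, at the generic point of $C$.

Suppose that $C$ is an lc center. Tie breaking puts us in situation
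\ref{adj}(A), with an arbitrarily small increase of $c$. Lemma
\ref{frac} gives $1+\gamma_x\leq a\xi$. So $q\leq a$.

Otherwise we are in situation \ref{adj}(B), and Lemma \ref{frac} gives
$1+\gamma_x\leq a\xi+\kappa C^2$. If $C^2<0$, then again $q\leq a$. In
any case $C^2\leq u^2\xi^2$ by the Hodge index theorem, so
\begin{equation}\label{I}
1+\gamma_x\leq a\xi+\kappa u^2\xi^2.
\end{equation}
This gives (i). In case (ii), $1+\gamma_x\geq r^2-r+1\geq\frac34r^2$
and $r\geq 2$. Dividing \eqref{I} by $\xi^2$ gives
$\frac34q^2\leq\frac12aq+u^2$, which is the claim.

For (iii), blow up $x$, and apply \ref{adj}(B) to the strict transforms
$\hat\Delta$, $\hat S$, $\hat C$ and to the pull-back of $H$. The
number $\kappa$ does not change. Since $\mult_x\Delta\geq 2$, we have
$(K+\hat\Delta)\cdot\hat C\leq(1+c)\xi$. On $\hat S^\nu$, the
exceptional divisor $E$ satisfies $E^2=-e$, $E\cdot H=0$ and
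$E\cdot\hat C=r$. So $\hat C^2\leq u^2\xi^2-r^2/e$ by the Hodge index
theorem. Since $B\geq 0$, we get
\begin{equation}\label{II}
\kappa(r^2/e-u^2\xi^2)\leq a\xi.
\end{equation}
Put $\theta=eu^2/q^2$. We may assume $\theta<1$. Then \eqref{II} reads
$\kappa u^2\xi^2\leq a\xi\theta/(1-\theta)$, and \eqref{I} gives
$r\leq a\xi/(1-\theta)$. That is, $q^2\leq aq+eu^2$.
\end{proof}

\section{\bf Cutting down}

Fix $m\geq 77$. Let $\zeta\subset X$ be a subscheme of length 1 or 2,
with support $\Sigma\subset U$. Trivialize $mH$ near $\Sigma$, and let
$A\subset\OO_\zeta$ be the image of $H^0(X,mH)$.

\begin{defn}
A {\it stage} consists of a morphism $g:Z\to X$ from a nonsingular
projective variety, a $\bQ$-divisor $M$ on $Z$ whose fractional part
has simple normal crossing support, and a nonzero $\OO_X$-linear map
$$\psi:\GG(M):=g_*\OO_Z(K_Z+\up{M})\longrightarrow\OO_\zeta.$$
We require that $\psi(H^0(\GG(M)))\subset A$. We also require that,
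near $\Sigma$, the sheaf $\GG(M)$ is a subquotient of $\OO_X$ and
$\psi$ is induced by restriction to $\zeta$.

The {\it center} of the stage is $g(Z)$. The stage has {\it cost} $c$
if $M-(76-c)g^*H$ is nef, and is ample when $\dim Z<3$.

If the center is not a point, write $\fm_z\OO_Z=\OO_Z(-E_z)$ for
$z\in\Sigma$. Rational numbers $b_z\geq 0$ are {\it defects} of the
stage if $\psi$ vanishes on $\GG(M-\sum b_zE_z)$.
\end{defn}

Passing to a higher log resolution does not change $\GG(M)$. Ampleness
is restored by subtracting a very small exceptional divisor, which does
not change round-ups. So we may always assume that the $E_z$ are
divisors, and that all divisors under discussion have simple normal
crossing support.

A resolution $g:Z\to X$ with $M=(m-1)g^*H$ is a stage of cost 0, the
{\it initial stage}. The multiplier ideal of $\fm_z^j$ is
$\fm_z^{j-2}$. So this stage has defects $b_z=n_0$, where
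$$n_0:=4\ \text{ if $\Sigma$ is one point},\qquad
n_0:=3\ \text{ if $\Sigma$ is two points}.$$

\begin{lem}\label{cut}
Consider a stage with $g$ generically finite, of cost $c$ and with
defects $b_z$. Let $G\equiv\rho g^*H$ be a $\bQ$-divisor with
$G\geq\sum k_zE_z$, where $k_z\geq b_z$ and $c+\rho<76$. Then, after an
arbitrarily small increase of $G$ and $\rho$, there are
$\lambda\in(0,1]$ and a prime divisor $F\subset Z$ which carries a
stage of cost $c+\lambda\rho$. If $g(F)$ is not a point, this stage has
defects $(b_z-\lambda k_z)^+$.
\end{lem}

\begin{proof}
Write $g^*H$ as an ample divisor plus an effective divisor $E'$ with
general coefficients, whose support contains that of $G$. Add a small
multiple of $E'$ to $G$, and increase $\rho$ accordingly. Let $\lambda$
be the least number such that $\psi$ vanishes on $\GG(M')$, where
$M'=M-\lambda G$. Then $0<\lambda\leq 1$, and
$M'-(76-c-\lambda\rho)g^*H$ is ample. Exactly one component $F$ of $G$
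has an integral coefficient in $M'$, and $\psi$ does not vanish on
$\GG(M'+F)$.

By Kawamata--Viehweg vanishing, the sequence
$$0\to\GG(M')\to\GG(M'+F)\to g_*\OO_F(K_F+\up{M'|_F})\to 0$$
is exact, and it stays exact on global sections. So $\psi$ induces a
stage $(F,M'|_F)$.

Suppose $g(F)$ is not a point, and put
$E=\sum(b_z-\lambda k_z)^+E_z$. As $-E$ is $g$-nef, sections of
$K_F+\up{(M'-E)|_F}$ lift, locally over $X$, to $\GG(M'-E+F)$. Since
$F$ is not a component of any $E_z$, we have
$\up{M'-E}+F\leq\up{M-\sum b_zE_z}$. So $\psi$ vanishes on these lifts.
\end{proof}

Let the stage live on a resolution of a surface $S$, and put
$e_z=\mult_zS=-E_z^2$. By Riemann--Roch, Lemma \ref{cut} applies with
$k_z=b_z$ and with $\rho$ arbitrarily close to
\begin{equation}\label{rho}
u(S)\Big(\sum e_zb_z^2\Big)^{1/2}.
\end{equation}
From now on we suppress arbitrarily small corrections of this kind.
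This is harmless, because all our final inequalities are strict.

\begin{lem}\label{end}
Consider a stage of cost $c$, and let $\ell_z$ be the length of
${\rm Im}\,\psi$ at $z$.
\begin{itemize}
\item[(i)] If the center is a point, then $A\supset{\rm Im}\,\psi$.
\item[(ii)] If the center is a curve $C$, then
$A\supset{\rm Im}\,\psi$ provided that the {\em total cost}
$$c+\sum_z\min\{b_z,\ell_z\}\frac{\mult_zC}{H\cdot C}$$
is less than $76$.
\item[(iii)] If $\psi$ is surjective at $z$, then near $z$ the center
is normal and $\GG(M)$ is its structure sheaf.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) is clear. In (ii), $E_z$ is the pull-back of a divisor of
degree $\mult_zC$ on $C^\nu$, and
$\GG(M-\ell_zE_z)=\fm_z^{\ell_z}\GG(M)$. Put
$E=\sum\min\{b_z,\ell_z\}E_z$. Then $\psi$ factors through
$\GG(M)/\GG(M-E)$, which has finite support. By assumption $M-E$ is
ample. So $H^1(\GG(M-E))=0$, and (ii) follows.

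In (iii), $\GG(M)$ is a quotient of $\OO_X$ near $z$. It is also a
torsion-free module over the normalization of the center. Both claims
follow.
\end{proof}

\section{\bf Separation of points and tangent vectors}

We keep the notation of Section 4.

\begin{setup}\label{first}{\bf The first cut.}
Put $(\sigma_0,u_0)=(7.5,14)$ if $\Sigma$ is one point, and
$(\sigma_0,u_0)=(9.44,12.2)$ if $\Sigma$ is two points. Let $L$ be the
line segment from $(3.38,22.25)$ to $(\sigma_0,u_0)$. We claim that
there are $(\sigma,u)\in L$ and an effective $\bQ$-divisor
$D\equiv\sigma H$ such that:
\begin{itemize}
\item[(1)] $\mult_zD\geq 1$ for all $z\in\Sigma$;
\item[(2)] $u(S)\leq u$ for every surface $S\supset\Sigma$;
\item[(3)] either $\sigma=\sigma_0$, or $D\geq S_0$ for some surface
$S_0\supset\Sigma$.
\end{itemize}

Indeed, the function $(420((1+1/\sigma)^3-1))^{1/2}$ is decreasing and
convex. At $3.38$, $7.5$ and $9.44$ its values are less than $22.23$,
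$13.84$ and $12.18$. So its graph lies strictly below $L$. Let $c_0$ be
the infimum of $c(S)$ over all $S\supset\Sigma$. If $c_0\geq\sigma_0$,
take $\sigma=\sigma_0$; then $D$ exists because
$\sigma_0^3H^3>\#\Sigma$. If $3.38\leq c_0<\sigma_0$, take $\sigma$
slightly larger than $c_0$. If $c_0<3.38$, take $\sigma=3.38$. In the
last two cases we can choose $D\geq S_0$. Property (2) follows from
Theorem \ref{surf} and Lemma \ref{cheap}.

Apply Lemma \ref{cut} to the initial stage and to $G=n_0g^*D$. The
perturbation of $G$, completed by a general ample divisor, is absorbed
into $D$. Put $\Delta=\lambda n_0D\equiv cH$. We get a stage of cost
$c$, the {\it first stage}, whose center $W$ lies in
$\Nklt(X,\Delta)$. Suppose that $W$ is not a point. At each $z$ where
the new $\psi$ is nonzero, we have the defect
$b_z=n_0-\mult_z\Delta>0$. By (1),
\begin{equation}\label{c}
c\leq\sigma(n_0-b_z).
\end{equation}
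\end{setup}

\begin{prop}\label{sub}
The space $A$ contains a nonzero $\OO_X$-submodule of $\OO_\zeta$.
\end{prop}

\begin{proof}
We may assume that $W$ is a curve or a surface. If it is a surface we
cut once more, using \eqref{rho}. By Lemma \ref{end}, it suffices to
check that $c+\rho<76$ for this cut, and that the total cost is less
than 76 whenever we arrive at a curve $C$. Any such $C$ lies in
$\Nklt(X,\Delta)$, so Proposition \ref{curve} applies to it. The
function $\Phi(a,v)$ is convex and increasing, has slope at most 1 in
$a$, and is at least $\max\{a,a/2+v\}$.

\medskip
{\bf Case 1.} In the first stage, ${\rm Im}\,\psi$ is supported at a
single point $x$.

If $\Sigma$ has two points, we replace $(\sigma,u)$ by the upper bounds
$(9.44,22.25)$ throughout this case. Then every surface through $x$ has
$u(S)\leq u$.

Put $e=\max\{1,\mult_x\down{\Delta}\}$ and $b=\min\{b_x,n_0-1\}$. Then
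$0<b\leq n_0-e$. We may use $b$ in place of $b_x$: if they differ, then
$W$ is a curve and $\ell_x\leq b$. By \eqref{c}, we may estimate with
$c=\sigma(n_0-b)$. With $a=2+c$, put
$$\Psi_1=\max\{\Phi(a,u),\Phi(2a/3,2u/\sqrt3)\},\qquad
\Psi_e=\Phi(a,\sqrt e\,u)\quad(e=2,3).$$
Then $\Psi_1\leq\Psi_2\leq\Psi_3$. Proposition \ref{curve} gives
$\mult_xC/(H\cdot C)\leq\Psi_e$.

The second cut has $\rho\leq b\sqrt e\,u$, and it leaves the defect
$(1-\lambda)b$. If $W$ is already a curve, put $\lambda=0$. Since
$\Psi_e\geq\sqrt e\,u$, both $c+\rho$ and, when $\ell_x=1$ on $C$, the
total cost are at most
$$T_1=c+(b-1)^+\sqrt e\,u+\min\{b,1\}\Psi_e.$$
If $\ell_x=2$ on $C$, then $n_0=4$, and $C$ is smooth at $x$ by Lemma
\ref{end}(iii). Note that $b>2$ forces $e=1$. So the total cost is at
most $\max\{T_1,T_2\}$, where
$$T_2=c+(b-2)^+u+\min\{b,2\}\Phi(a,u).$$

As a function of $b$, $T_1$ increases on $[0,1]$, because
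$\Psi_e\geq 2\sigma$ there. It is convex on $[1,n_0-e]$, and it
increases with $e$. So we need only evaluate it at $b=n_0-e$, for
$1\leq e<n_0$. Likewise $T_2$ increases on $[0,2]$, because
$\Phi(a,u)\geq 1+\sigma+u\geq 3\sigma$ there, and it is convex on
$[2,3]$. For fixed $b$, both are convex in $(\sigma,u)$. So it is
enough to consider the following values, which are rounded up.

\medskip
\centerline{\bf Table A}
$$\begin{array}{c|ccc|cc}
&\multicolumn{3}{c|}{T_1\text{ at }b=n_0-e}&\multicolumn{2}{c}{T_2}\\
(n_0,\sigma,u)&e=1&e=2&e=3&b=2&b=3\\ \hline
(4,\ 3.38,\ 22.25)&75.5&74.4&55.3&60.9&75.9\\
(4,\ 7.5,\ 14)&55.2&64.9&62.0&64.8&60.6\\
(3,\ 9.44,\ 22.25)&61.5&62.5&&&
\end{array}$$
All entries are less than 76.

\medskip
In the remaining cases $\Sigma=\{x,y\}$, and $\psi$ is surjective in
the first stage. Then $(X,\Delta)$ is lc near $x$ and $y$, and $W$ is
its only lc center there. Put $b=\max\{b_x,b_y\}$, so that
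$c\leq\sigma(3-b)$. For the curve $C$ at which we arrive, put
$\xi=H\cdot C$. By Lemma \ref{end}(iii), $C$ is smooth at the points
where $\ell_z\neq 0$.

\medskip
{\bf Case 2.} $W=C$ is a curve.

Then $\down{\Delta}=0$ near $x$, so $1/\xi\leq 2+c$. The total cost is
at most $c+2\min\{b,1\}(2+c)$. With $c=9.44(3-b)$, this is largest at
$b=1$, where it is less than 61.

\medskip
{\bf Case 3.} $W=S$ is a surface.

Then $u(S)\leq u$, and $0<b_z\leq 3-e_z$. So $e_z\leq 2$ and $b\leq 2$,
and \eqref{rho} gives $\rho\leq\min\{2bu,2\sqrt2u\}$. Suppose the
second cut leads to a curve $C$, and let $\ell\in\{1,2\}$ be the length
of ${\rm Im}\,\psi$ on it. Then $1/\xi\leq\Phi(2+c,u)$, and the total
cost is at most
\begin{equation}\label{tot}
c+\lambda\rho+\ell\min\{1,(1-\lambda)b\}/\xi.
\end{equation}

{\bf Subcase (i).} $(\sigma,u)=(9.44,12.2)$. Both $c+\rho$ and
\eqref{tot} are at most
$$c+2(b-1)^+u+2\min\{b,1\}\Phi(2+c,u),\qquad c=9.44(3-b).$$
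This increases on $[0,1]$ and is convex on $[1,2]$. At $b=1$ and $b=2$
it is less than 73.

\smallskip
Otherwise $D\geq S_0\supset\zeta$ by \ref{first}(3). Then the
multiplier ideal of $D$ already lies in the ideal of $\zeta$. So
$\Delta\leq D$ and $c\leq\sigma$. The bounds below are convex in
$(\sigma,u)$, so it suffices to check them at the two ends of $L$.
First, $c+\rho\leq\sigma+2\sqrt2u<67$. Next, \eqref{tot} is at most
$$\sigma+\max\{2\sqrt2u,\ \sqrt2u+\ell/\xi\}.$$

{\bf Subcase (ii).} $\ell=1$. The total cost is less than 67, since
$\sigma+\sqrt2u+\Phi(2+\sigma,u)<60$.

\smallskip
{\bf Subcase (iii).} $\ell=2$ and $1/\xi\leq\max\{2+\sigma,u/1.1\}$.
The total cost is less than 75.4.

\smallskip
{\bf Subcase (iv).} $\ell=2$ and $1/\xi>\max\{2+\sigma,u/1.1\}$. Now
$C^2\geq 0$ on $S^\nu$, by Proposition \ref{curve}. We improve the
second cut.

Let $(Z,M)$ be the first stage and let $F\subset Z$ be the strict
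transform of $C$. Write $\lambda G=\alpha F+G'$, where $G$ is the
divisor of the second cut and $F\not\subset G'$. As $\psi$ is
surjective on $\GG(M-\lambda G+F)$, this sheaf equals $\GG(M)=\OO_S$
near $x$ and $y$. Hence $0<\alpha\leq 1$.

Put $\beta=76-\sigma$ and $N=\beta g^*H$. Let $N-\alpha F=Q+\Gamma$ be
the Zariski decomposition, with $Q$ nef. Since $N-\lambda G$ is nef,
$\Gamma\leq G'$. Put $M''=M-\alpha F-\Gamma$. Then $M''-Q$ is ample,
and $F$ has an integral coefficient in $M''$. Sections of $\GG(M'')$
vanish along $C$, hence on $\zeta$. Also $\psi$ is surjective on
$\GG(M''+F)\supset\GG(M-\lambda G+F)$. As in Lemma \ref{cut}, we get a
stage $(F,M''|_F)$ with $\psi$ surjective and $\deg M''|_F>Q\cdot F$.
By Lemma \ref{end}(ii), it remains to show that $Q\cdot F>2$.

We have
$$\frac{N\cdot F}{N^2}=\frac{\xi\,u(S)^2}{\beta}
<\frac{1.1\cdot 22.25}{76-9.44}<\frac38.$$
With $C^*\geq F$ the numerical pull-back of $C$, it follows that
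$$Q^2\geq\Vol(N-\alpha C^*)\geq(N-\alpha C^*)^2
\geq N^2-2N\cdot F\geq N^2/4.$$
Put $s=Q\cdot N$. The Hodge index theorem gives $Q^2\leq s^2/N^2$. So
$N^2/2\leq s\leq N^2-\alpha N\cdot F$. The function $s-s^2/N^2$
decreases on this interval, and $\alpha\,Q\cdot F=s-Q^2\geq s-s^2/N^2$.
Therefore
$$Q\cdot F\geq N\cdot F-\frac{\alpha(N\cdot F)^2}{N^2}
\geq\beta\xi-u^2\xi^2.$$

So we need $\sigma+u^2\xi+2/\xi<76$. The left side is convex in $\xi$,
and $1/\Phi(2+\sigma,u)\leq\xi\leq 1.1/u$. At the lower end it equals
$3\Phi(2+\sigma,u)-2<73.4$. At the upper end it is less than
$\sigma+2.92u<69$. This completes the proof.
\end{proof}

\begin{thm}\label{main}
Let $V$ be a nonsingular projective 3-fold of general type. Then
$|mK_V|$ embeds $U(V)$ for all $m\geq 77$.
\end{thm}

\begin{proof}
By \ref{red} we work on a minimal model. Proposition \ref{sub}, for
$\zeta$ of length 1, shows that $|mH|$ has no base point in $U$.

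Let $\zeta$ have length 2. By Proposition \ref{sub}, $A$ contains a
submodule of length 1. This is the kernel of $\OO_\zeta\to\bC(z)$ for
some $z\in\Sigma$. Since $z$ is not a base point, $A=\OO_\zeta$.
\end{proof}

\begin{cor}
For each $m\geq 77$, there is a finite union of closed uniruled
subvarieties of $V$ whose complement is embedded by $|mK_V|$.
\end{cor}

\begin{proof}
Write $V\setminus U(V)$ as a countable union of closed uniruled
subvarieties $Z_i$. Each component of the base locus, and of the locus
where $d\varphi_m$ is not injective, lies in some $Z_i$. Each component
of the set of pairs $x\neq y$ with $\varphi_m(x)=\varphi_m(y)$ lies in
some $Z_i\times V$ or $V\times Z_i$. There are finitely many such
components.
\end{proof}

\section{\bf Higher dimensions}

In this section $X$ is the canonical model of an $n$-fold of general
type, so that $H$ is ample.

\begin{prop}\label{center}
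There is an integer $l$, depending only on $n$, with the following
property. Let $\Delta\sim_\bQ cH$ be effective. Let $W$ be a subvariety
of dimension $d>0$ which meets $U$. Assume that $W=X$, or that
$(X,\Delta)$ is lc at the generic point of $W$ and has $W$ as an lc
center. Then
$$(H^d\cdot W)^{1/d}\geq\frac1{l(3+2c)}.$$
\end{prop}

\begin{proof}
For $W=X$, apply Theorem \ref{birkar} to $N=K_X$. Otherwise, by tie
breaking and a passage to the limit in $c$, we may assume that we are
in situation \ref{adj}(A).

Take a log resolution of $W^\nu$, with reduced exceptional divisor $E$.
Run a $(K+\frac12E)$-minimal model program over $W^\nu$ \cite{BCHM}. It
ends with a $\bQ$-factorial $\frac12$-lc variety $Z$ on which
$K_Z+\frac12E_Z$ is nef over $W^\nu$. As $W$ is not uniruled, $K_Z$ is
pseudo-effective \cite{BDPP}.

On a high resolution $Z'$ of $Z$, write the pull-back of
$K_Z+\frac12E_Z$ as $K_{Z'}+\Gamma$. Over $W^\nu$ we have
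$$\Gamma-B_{Z'}\equiv(K_{Z'}+\Gamma)+J_{Z'},$$
which is relatively nef. Its push-forward to $W^\nu$ is $-B\leq 0$. By
the negativity lemma $B_{Z'}\geq\Gamma$, and so $B_Z\geq\frac12E_Z$.
Together with Lemma \ref{frac}, this gives $\up{H_Z}-H_Z\leq 2B_Z$,
where $H_Z$ is the pull-back of $H$.

The divisor $N=K_Z+\up{H_Z}$ is integral, and $N$ and $N-K_Z$ are big.
By Theorem \ref{birkar}, $\Vol(N)\geq l^{-d}$. Since
$(1+c)H_Z\equiv K_Z+B_Z+J_Z$, the divisor
$$(3+2c)H_Z-N\equiv K_Z+(2B_Z+H_Z-\up{H_Z})+2J_Z$$
is pseudo-effective. Hence $(3+2c)^dH^d\cdot W\geq\Vol(N)$.
\end{proof}

\begin{thm}\label{higher}
For each $n$ there is an integer $N(n)$ such that $|mK_Y|$ embeds
$U(Y)$ for all $m\geq N(n)$ and all nonsingular projective $n$-folds
$Y$ of general type.
\end{thm}

\begin{proof}
{\bf Step 1.} Let $x\neq y$ be points of $U$. We use the induction of
Angehrn and Siu (\cite{AS}, \cite[\S 6]{Ko97}, \cite[\S 5]{Ta06}). It
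produces effective divisors $\Delta_i\sim_\bQ c_iH$ and subvarieties
$W_i$, for $0\leq i\leq s$, with the following properties.
\begin{itemize}
\item $\Delta_0=0$ and $W_0=X$. The dimensions $d_i$ of the $W_i$
decrease strictly to $d_s=0$, and each $W_i$ contains $x$ or $y$.
\item For $i\geq 1$, the pair $(X,\Delta_i)$ is lc at the generic point
of $W_i$, and has $W_i$ as an lc center.
\item $c_{i+1}\leq c_i+2d_i(H^{d_i}\cdot W_i)^{-1/d_i}+1$.
\item $\Nklt(X,\Delta_s)$ contains $x$ and $y$, and $W_s$ is an
isolated point of it.
\end{itemize}
By Proposition \ref{center}, $c_{i+1}\leq c_i+2nl(3+2c_i)+1$. So
$c_s+1<m_0$ for an integer $m_0$ depending only on $n$.

Let $m\geq m_0$. Nadel vanishing gives a section of $mH$ which vanishes
at exactly one of $x$ and $y$. The same induction for a single point
shows that $|mH|$ has no base point in $U$. So $\varphi_m$ is defined
and injective on $U$.

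\smallskip
{\bf Step 2.} Let $x\in U$, and consider the members of $|m_0H|$ which
pass through $x$. The very general point of any curve through $x$ lies
in $U$. So, by Step 1, $x$ is an isolated base point of this system.

Let $\Delta$ be half the sum of $2n+2$ general members. Then $x$ is an
isolated point of $\Nklt(X,\Delta)$. Since $\mult_x\Delta\geq n+1$, the
multiplier ideal of $\Delta$ lies in $\fm_x^2$. By Nadel vanishing,
$H^0(X,mH)$ surjects onto $\OO_X/\fm_x^2$ for $m>(n+1)m_0+1$. So
$N(n)=(n+1)m_0+2$ will do.
\end{proof}

\section{\bf Examples}

\begin{exmp}\label{K3}
Give $x_1,x_2,x_3,x_4$ the weights $5,6,22,33$, and put
$$f=x_4^2+x_3^3+x_2^{11}+x_1^{12}x_2.$$
This polynomial has an isolated critical point. It defines a K3 surface
$S\subset\bP(5,6,22,33)$ with Du Val singularities, one of Reid's 95
families (see \cite{IF}).

Let $f_d$ be a general form of ordinary degree $d\gg 0$. Let
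$V_0\subset\bP^4$ be the closure of $\{f+f_d=0\}$. By Bertini's
theorem, its only singular point is the origin. The weighted blow-up of
that point has exceptional divisor $S$. Let $V$ be a resolution of this
blow-up. The analytic type of the singularity does not depend on
$d\gg 0$. So $|K_V|$ contains all polynomials of degree at most $d-5$
which lie in a fixed power of the maximal ideal. Thus $V$ is of general
type.

The weights add up to 66. Hence the residue form $\Omega$, which
generates $\omega_{V_0}$ at the origin, has a simple pole along $S$. So
every $m$-canonical form on $V$ is $h\,\Omega^m$, with $h$ of weighted
order at least $m$. Its restriction to $S$ is given by the part of $h$
of weight $m$.

Since $52-33=19$ is not a sum of fives and sixes, no monomial of weight
52 involves $x_4$. So $|52K_V|$ does not separate a general point of
$S$ from its image under $x_4\mapsto-x_4$. The surface $S$ is not
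uniruled, so a very general such pair lies in $U(V)$. This proves
Theorem \ref{B}.
\end{exmp}

\begin{exmp}\label{flip}
Let $r\geq 2$, and let $\bC^*$ act on $\bC^4\setminus\{x_1=x_2=0\}$
with weights $(1,r,-1,-r-1)$. The quotient has canonical sheaf
$\OO(1)$. It has one singular point, of the terminal type
$\frac1r(1,-1,-1)$. The curve $C=\{x_3=x_4=0\}=\bP(1,r)$ contracts to
an isolated singularity.

Take a projective 3-fold whose only singular point is this one. Form a
double cover branched along a general, sufficiently ample divisor, and
restore the curve $C$ over both singular points. The result $X$ is
terminal, and $K_X$ is ample. For $m<r$, the only form of degree $m$ on
$\bP(1,r)$ is $x_1^m$, up to scalars. So $|mK_X|$ separates no two
points of $C$, although all but one of them are smooth points of $X$.
Since $r$ is arbitrary, $U$ cannot be replaced by the smooth locus of
the canonical model in Theorems \ref{A} and \ref{C}.
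\end{exmp}

\end{document}
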